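\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\ddJ}{\partial\partial_J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The quaternionic Calabi problem]{Weak solutions of the quaternionic Calabi problem on compact hyperhermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the quaternionic Calabi problem of Alesker and Verbitsky in the weak sense on every compact hyperhermitian manifold. For a right hand side in $L^p$, $p>2$, there is a H\"older continuous solution. It is unique and Lipschitz stable when the right hand side has a positive lower bound. For smooth positive data it is smooth outside a closed set of measure zero.
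\end{abstract}

\maketitle

\section{Introduction}

Yau's theorem \cite{Y} prescribes the volume form of a K\"ahler metric by means of the complex Monge-Amp\`ere equation. Alesker and Verbitsky \cite{AV10} proposed its counterpart in hypercomplex geometry. A hyperhermitian metric on a manifold $(M,I,J,K)$ of real dimension $4n$ is encoded by a $(2,0)$-form $\Om$, and it is called HKT if $\partial\Om=0$. Given a positive function $f$, one looks for a function $u$ and a constant $c>0$ with
\begin{equation}\label{MA}
(\Om+\ddJ u)^n=cf\,\Om^n,\qquad \Om+\ddJ u\ge0 .
\end{equation}
They conjectured that \eqref{MA} is smoothly solvable on compact HKT manifolds with holomorphically trivial canonical bundle. By \cite{V09} this would produce balanced HKT metrics. The question has also been raised without the assumption on the canonical bundle, and for general hyperhermitian metrics; see \cite{AS13,DS,Sr24}.

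The uniform a priori estimate is known in full generality, by the work of Alesker-Verbitsky \cite{AV10}, Alesker-Shelukhin \cite{AS13,AS17} and Sroka \cite{Sr24}. The existence theorems need special geometry. Smooth solutions were found by Alesker \cite{A13} on flat hyperk\"ahler manifolds, by Dinew and Sroka \cite{DS} on hyperk\"ahler manifolds, and by Gentili and Vezzoni \cite{GV} on locally conformally hyperk\"ahler ones. Weak solutions have long been available for the Dirichlet problem \cite{A03,HL,Sr20}. On closed manifolds the result nearest to ours is a recent theorem of Gentili, Trusiani and Vezzoni \cite{GTV}: the equation has a unique continuous solution on a compact HKT manifold which is \emph{locally flat}, that is, locally isomorphic to $\mathbb H^n$.

In the complex case weak solutions are usually built from smooth ones. Here the second order estimate is missing (see the discussion in \cite{DS}). On a general hypercomplex manifold there are also no quaternionic coordinates, so the local theory in $\mathbb H^n$ does not apply.

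\medskip
{\it Results.} In what follows $(M,I,J,K,g)$ is a compact connected hyperhermitian manifold of real dimension $4n$, $n\ge2$. Nothing is assumed about its curvature, its holonomy or $\partial\Om$. For continuous $\Om$-plurisubharmonic ($\Om$-psh) functions the left hand side of \eqref{MA} is the measure defined in \cite{AV06}; we recall it in Section~\ref{S2}.

\medskip
\noindent{\bf Theorem A.} {\em Let $0\le f\in L^p(M)$, $p>2$, have positive integral. Then there are a unique constant $c>0$ and a continuous $\Om$-psh function $u$ solving \eqref{MA}. Every such solution is H\"older continuous. If $f\ge c_0$ for a constant $c_0>0$, then $u$ is unique up to an additive constant.}
\medskip

Thus both the flatness and the HKT assumption can be removed from the theorem of \cite{GTV}. The threshold $p>2$ is already the optimal one in $\mathbb H^n$ \cite{Sr20}. Our H\"older exponent depends on the manifold, on $p$ and on $\|cf\|_p$. Uniqueness comes from the next estimate.

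\medskip
\noindent{\bf Theorem B.} {\em Let $u,v$ be continuous $\Om$-psh functions with $\sup_Mu=\sup_Mv=0$ and
\[
(\Om+\ddJ u)^n=f\,\Om^n,\qquad(\Om+\ddJ v)^n=h\,\Om^n .
\]
Suppose that $\|f\|_p,\|h\|_p\le B$ for some $p>2$, and that $f\ge c_0>0$. Then
\[
\|u-v\|_\infty\le C\,\|f^{1/n}-h^{1/n}\|_{np},
\]
where $C$ depends only on $p,B,c_0$ and the manifold.}
\medskip

For the data considered by Alesker and Verbitsky the weak solution is a classical one almost everywhere.

\medskip
\noindent{\bf Theorem C.} {\em If $f$ is smooth and positive, then there is a closed set $\Sigma\subset M$ of measure zero such that on $M\setminus\Sigma$ the solution $u$ is smooth and $\Om+\ddJ u>0$.

In particular, let $\Om$ be HKT and let the canonical bundle of $(M,I)$ be holomorphically trivial. Then there is a H\"older continuous $\Om$-psh function $u$ such that, outside a closed set of measure zero, $\Om+\ddJ u$ is a smooth, balanced, Chern-Ricci flat HKT metric.}
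\medskip

We do not prove that $\Sigma$ is empty, so the smooth form of the conjecture is not decided here.

The method behind Theorem B is due to Ko\l odziej and Nguyen \cite{KN}, who introduced it for the complex equation on Hermitian manifolds. A barrier shows that $u-v$ is close to each of its extreme values on a set of definite volume. Between those two sets, every dyadic collar of $u-v$ carries a definite amount of Laplacian mass, so there cannot be many collars. We use this argument twice: for uniqueness, and to show that $u$ has a tangent paraboloid from below at almost every point. The latter is the main step towards Theorem C. The proof in \cite{KN} relies on smooth solutions. We replace them by solutions of an auxiliary equation which is smoothly solvable on every hyperhermitian manifold (Proposition~\ref{resolvent}).

\section{Preliminaries}\label{S2}

We fix exponents $2<q<p$. The Riemannian measure $\mu$ is scaled to have mass one, and $\Vol$ and $\|\cdot\|_r$ refer to it. A $(2n,0)$-form $F\Om^n$ is identified with the measure $F\mu$, and $F$ is called its density. Constants $C$ may always depend on the manifold and on $p,q$.

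We first recall some standard facts (see \cite{AV06,AS13,DS}). The operators $\partial$ and $\partial_J=J^{-1}\bar\partial J$ are anticommuting odd derivations of square zero on the forms of type $(*,0)$. The Obata connection $\nabla$ is the torsion free connection preserving $I,J,K$. For a symmetric bilinear form $Q$ put
\[
\pi Q=\tfrac14\big(Q+Q(I\cdot,I\cdot)+Q(J\cdot,J\cdot)+Q(K\cdot,K\cdot)\big),
\qquad \cH u=\pi(\nabla du).
\]
Forms with $\pi Q=Q$ are called hyperhermitian. They correspond linearly to $J$-real $(2,0)$-forms. We normalise so that
\[
g\leftrightarrow\Om,\qquad g+\cH u\leftrightarrow\Om_u:=\Om+\ddJ u,\qquad
\pi(du\otimes du)\leftrightarrow\partial u\wedge\partial_Ju .
\]
At a given point one can write $\Om=\sum e_{2i-1}\wedge e_{2i}$ and $Q\leftrightarrow\sum\lambda_i\,e_{2i-1}\wedge e_{2i}$ in a suitable unitary coframe. For $Q\ge0$ set
\[
\cD(Q)=(\lambda_1\cdots\lambda_n)^{1/n}=({\det}_gQ)^{1/4n}.
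\]
A smooth function $u$ is $\Om$-psh if $g+\cH u\ge0$, and then $\Om_u^n$ has density $\cD(g+\cH u)^n$. Minkowski's determinant inequality gives
\begin{equation}\label{mink}
\cD(Q+Q')\ge\cD(Q)+\cD(Q'),\qquad \cD(\pi N)\ge({\det}_gN)^{1/4n},
\end{equation}
for hyperhermitian $Q,Q'\ge0$ and symmetric $N\ge0$.

If $P$ is a product of $k$ semipositive $(2,0)$-forms and $\tau$ is a $(2n-2k,0)$-form, then
\begin{equation}\label{pos}
|\tau\wedge P|\le C|\tau|\,P\wedge\Om^{n-k}.
\end{equation}
Indeed, by multilinearity we may suppose that each factor has only one nonzero eigenvalue. Then, by the Gram-Schmidt process, $P$ is a nonnegative multiple of $e_1\wedge\dots\wedge e_{2k}$ in some coframe as above.

\begin{lemma}\label{parts}
Let $u_1,\dots,u_{n-1}$ be smooth $\Om$-psh functions, and put
\[
S=\Om_{u_1}\wedge\dots\wedge\Om_{u_{n-1}},\qquad
\widehat S=\Om\wedge(\Om+\Om_{u_1})\wedge\dots\wedge(\Om+\Om_{u_{n-1}}).
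\]
Then for all $w,\chi\in C^2(M)$,
\[
\Big|\int_M\chi\,\ddJ w\wedge S\Big|\le C\|\chi\|_{C^2}\int_M|w|\,\widehat S .
\]
\end{lemma}

\begin{proof}
Apply the formal adjoints of $\partial$ and $\partial_J$ to the constant $1$. This gives smooth $(1,0)$-forms $\alpha,\alpha'$ such that $\int\partial\eta=\int\alpha\wedge\eta$ and $\int\partial_J\eta=\int\alpha'\wedge\eta$ for every $(2n-1,0)$-form $\eta$. Use these identities to move both derivatives away from $w$. Since $\partial\Om_{u_i}=\partial\Om$ and $\partial_J\Om_{u_i}=\partial_J\Om$, we get a sum of terms $\int w\,\tau\wedge P$, where $|\tau|\le C\|\chi\|_{C^2}$ and $P$ is a product of some of the $\Om_{u_i}$. Now apply \eqref{pos}.
\end{proof}

By induction on the number of nonzero $u_i$, the lemma gives the Chern-Levine-Nirenberg inequality
\begin{equation}\label{CLN}
\int_M\Om_{u_1}\wedge\dots\wedge\Om_{u_n}\le C\prod_i(1+\|u_i\|_\infty).
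\end{equation}
Let $\cP$ be the closure in $C(M)$ of the set of smooth $\Om$-psh functions. We shall see in Corollary~\ref{visc} that it consists of all continuous $\Om$-psh functions. Changing one factor at a time, and using Lemma~\ref{parts} and \eqref{CLN}, we see that the positive measures $\Om_{u_1}\wedge\dots\wedge\Om_{u_n}$ extend to $u_i\in\cP$ and are weakly continuous under uniform convergence. These are the measures of \cite{AV06}. For $v,w\in\cP$ and $a,b\ge0$ with $a+b\le1$, we have $av+bw\in\cP$ and
\begin{equation}\label{super}
\Om_{av+bw}^n\ge a^n\Om_v^n+b^n\Om_w^n .
\end{equation}

\begin{lemma}\label{linear}
{\rm(a)} If $u\in\cP$ and $\sup_Mu=0$, then $\|u\|_1\le C$.

{\rm(b)} The set $\{u\in\cP:|u|\le H\}$ is relatively compact in $L^1$. For small $r$ its elements satisfy
\[
\int_M\Big(\max_{d(x,y)\le r}u(y)-u(x)\Big)\,d\mu(x)\le C(H)\,r .
\]
\end{lemma}

\begin{proof}
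We may take $u$ smooth. The operator $\Delta=\tr_g\nabla d$ is elliptic, and $\Delta u\ge-4n$. The weak Harnack inequality \cite[Theorem 8.18]{GT}, applied to $-u$ along chains of balls, gives (a).

Integrating $\Delta e^u=e^u(\Delta u+|du|^2)$ we get $\|du\|_2\le C(H)$, and compactness follows. By the local maximum principle \cite[Theorem 9.20]{GT}, the integrand in (b) is at most
\[
Cr^{-4n}\int_{d(x,y)\le Cr}|u(y)-u(x)|\,d\mu(y)+Cr^2 .
\]
The integral of this in $x$ does not exceed $Cr\|du\|_1+Cr^2$.
\end{proof}

Barriers will come from the complex equation. We need the following facts about a compact Hermitian manifold $(X,\omega)$ of complex dimension $d$.
\begin{itemize}
\item[(i)] For smooth $F>0$ there are $c>0$ and a smooth $\omega$-psh function $w$ with $(\omega+dd^cw)^d=cF\omega^d$ and $\sup w=0$ \cite{TW}.
\item[(ii)] Fix $r>1$ and $B>0$. The smooth $\omega$-psh functions with supremum zero, whose Monge-Amp\`ere densities have $L^r$ norm less than $B$, form a relatively compact set in $C(X)$ (\cite{DK}, \cite[Corollaries 5.6 and 5.10]{KN15}). Their total Monge-Amp\`ere masses have a positive lower bound \cite[Proposition 2.4]{KN}.
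\end{itemize}
The comparison of complex and quaternionic determinants used below appears in \cite{Sr20,Sr24}.

\begin{lemma}[barriers]\label{barrier}
There is $m>0$ with the following property. For every $k\ge0$ with $\|k\|_{nq}\le1$ there are smooth $\Om$-psh functions $w_j$, converging uniformly to a function $w$, such that
\[
-1\le w\le0,\qquad\liminf_j\cD(g+\cH w_j)\ge mk\quad\text{a.e.}
\]
In particular $\Om_w^n\ge(mk)^n\Om^n$.
\end{lemma}

\begin{proof}
Choose smooth $F_j\ge1$ with $\|F_j\|_{q/2}<3$ and $F_j\to1+k^{2n}$ almost everywhere. Let $(w_j,c_j)$ be given by (i) on $(M,I,g)$. The maximum principle gives $c_j\le1$. By (ii) we have $c_j\ge1/C$ and $-C\le w_j\le0$, where $C\ge1$ does not depend on $k$, and a subsequence of $w_j$ converges uniformly.

Since $\nabla$ is torsion free and preserves $I$, the metric of $\omega+dd^cw_j$ is, for a suitable normalisation of $d^c$,
\[
N_j=g+\tfrac12\big(\nabla dw_j+\nabla dw_j(I\cdot,I\cdot)\big).
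\]
We have $\pi N_j=g+\cH w_j$ and $\det_gN_j=(c_jF_j)^2$. So \eqref{mink} gives $\cD(g+\cH w_j)\ge(c_jF_j)^{1/2n}$. It remains to divide $w_j$ by $C$. The last assertion follows from Fatou's lemma.
\end{proof}

The next statement is a quaternionic version of \cite[Proposition 2.5]{KN}.

\begin{proposition}[minimum principle]\label{minp}
Let $u\in\cP$ and $v\in(1-\sigma)\cP$, where $0<\sigma<1$, and let $0<\theta<1$. Then the inequality $\Om_u^n\le\theta\,\Om_v^n$ cannot hold on a neighbourhood of the set where $u-v$ attains its minimum.
\end{proposition}

\begin{proof}
Put $\varphi=u-v-\min(u-v)$. For $t>0$ let $\chi(s)=(t-s)_+^3$ and $\rho=-\chi'(\varphi)$, and define
\[
a_i=\int_M\rho\;\Om_u^i\wedge\Om_v^{n-i},\qquad a=\max_{0\le i\le n}a_i .
\]
For smooth $u,v$ we have $\ddJ\chi(\varphi)\ge\rho\,(\Om_v-\Om_u)$ and $\Om\le\sigma^{-1}\Om_v$. Hence Lemma~\ref{parts}, with $S=\Om_u^i\wedge\Om_v^{n-1-i}$, gives
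\[
a_i-a_{i+1}\le C(\sigma)\sum_j\int_M\chi(\varphi)\,\Om_u^j\wedge\Om_v^{n-j}.
\]
This inequality passes to uniform limits. As $\chi(\varphi)\le t\rho$, we obtain $a\le a_n+C(\sigma)\,ta$. Also $a\ge a_0\ge\sigma^n\int\rho\,d\mu>0$. If the proposition were false, then $a_n\le\theta a$ for all small $t$, which is a contradiction.
\end{proof}

We now derive uniform estimates. As in \cite{LPT,GL}, barriers take the place of capacities. For smooth solutions part (a) is due to Sroka \cite{Sr24}.

\begin{proposition}\label{unif}
Let $u\in\cP$ satisfy $\Om_u^n=f\Om^n$ with $\|f\|_p\le B$.

{\rm(a)} We have $\max u-\min u\le C(B)$.

{\rm(b)} There is $\kappa=\kappa(n,p,q)>0$ such that, if $v\in\cP$ and $|u|,|v|\le H$, then
\[
\max_M(v-u)\le C(B,H)\,\|(v-u)_+\|_1^{\kappa}.
\]
\end{proposition}

\begin{proof}
For $v\in\cP$ and $0<s\le1/2$ put $\psi=u-(1-2s)v$ and
\[
U=\{\psi<\min\psi+2s\},\qquad\tau^n=B\Vol(U)^{1/q-1/p}.
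\]
By H\"older's inequality Lemma~\ref{barrier} applies to $k=\tau^{-1}f^{1/n}\mathbf 1_U$. Let $w$ be the barrier and $z=(1-2s)v+sw\in(1-s)\cP$. All minimum points of $u-z$ lie in $U$, and there $\Om_z^n\ge(sm/\tau)^n\Om_u^n$. Proposition~\ref{minp} forces $sm\le\tau$, that is,
\begin{equation}\label{vol}
\Vol(U)\ge s^\gamma/C(B),\qquad\gamma=npq/(p-q).
\end{equation}
For $v=0$ and $s=1/2$, this and Lemma~\ref{linear}(a) give (a).

To get (b), suppose that $b=\max(v-u)>0$ and take $s=b/(8H+4)$. On $U$ we have $v-u\ge b-4sH-2s=b/2$. So \eqref{vol} gives (b) with $\kappa=1/(1+\gamma)$.
\end{proof}

\section{Existence of continuous solutions}\label{S3}

Let $Q$ be any hyperhermitian form and $k>0$. Define $\cG(Q,k)$ to be the unique real number $s$ such that
\[
Q-sg>0,\qquad\cD(Q-sg)=k .
\]
The function $\cG$ is smooth and $\cG(ag,k)=a-k$. For smooth $u$, the conditions $\Om_u>0$ and $\Om_u^n=k^n\Om^n$ together mean that $\cG(g+\cH u,k)=0$. The inequality between the arithmetic and geometric means gives
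\begin{equation}\label{bell}
\cG(Q,k)=\min_A\big\{\tr(AQ)-\nu(A)k\big\},\qquad\nu(A)=4n(\det A)^{1/4n}\in(0,1].
\end{equation}
Here $A$ runs over the positive symmetric endomorphisms of trace one commuting with $I,J,K$, and the minimiser is proportional to $(Q-sg)^{-1}$. Hence $\cG$ is jointly concave. Its derivative in $Q$ is positive definite, and it is decreasing and $1$-Lipschitz in $k$.

Let $f$ be continuous and positive. We call $u$ a \emph{limit solution} with density $f$ if there are smooth functions $u_j$ such that
\begin{equation}\label{limit}
u_j\to u\quad\text{and}\quad s_j:=\cG(g+\cH u_j,f^{1/n})\to0\quad\text{uniformly.}
\end{equation}
This property survives uniform convergence of $u$ and $f$, as long as the limit density is positive. It implies that $u$ is a viscosity solution of $\cG(g+\cH u,f^{1/n})=0$.

\begin{lemma}\label{limweak}
A limit solution $u$ with density $f$ is a uniform limit of smooth $\Om$-psh functions $\hat u_j$ with $\Om_{\hat u_j}^n\ge(1-o(1))f\Om^n$. Moreover $\Om_u^n=f\Om^n$.
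\end{lemma}

\begin{proof}
Put $\eta_j=\|s_j\|_\infty$ and $\hat u_j=u_j/(1+\eta_j)$. Then
\[
(1+\eta_j)\Om_{\hat u_j}=(\Om_{u_j}-s_j\Om)+(\eta_j+s_j)\Om .
\]
The first summand is positive and its $n$-th power is $f\Om^n$. Therefore
\[
0\le\Om_{\hat u_j}^n-(1+\eta_j)^{-n}f\Om^n\le2n\eta_j\,\Om_{\hat u_j}^{n-1}\wedge\Om .
\]
By \eqref{CLN} the mass of the right hand side tends to zero.
\end{proof}

The following equation is our source of smooth functions. The idea that a large zero order coefficient yields second order bounds, however degenerate the equation, comes from stochastic control theory \cite{Kr}.

\begin{proposition}\label{resolvent}
There is $\beta_0\ge1$, depending only on the manifold, with the following property. For $\beta\ge\beta_0$, $\lambda\ge0$, and smooth functions $\psi$ and $k>0$, the equation
\begin{equation}\label{res}
\cG(g+\cH w,\,ke^{\lambda w})=\beta(w-\psi)
\end{equation}
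has a unique smooth solution $w$.
\end{proposition}

\begin{proof}
By the maximum principle a smooth subsolution of \eqref{res} lies below a smooth supersolution. This gives uniqueness. For existence, join $\psi$ by a segment to $-\cG(g,k)/\beta$, for which $w=0$ is a solution. The linearised operator is elliptic with negative zero order coefficient, so it is invertible. It suffices to bound $w$ in $C^2$. The equation is then uniformly elliptic and concave, and the Evans-Krylov and Schauder estimates \cite[Chapter 17]{GT} complete the continuity method.

In this proof $C$ depends only on the manifold, while $C'$ may also depend on $\beta,\lambda,k,\psi$. At a maximum of $w$ we have $\beta(w-\psi)\le1$, and at a minimum $\beta(w-\psi)\ge1-ke^{\lambda w}$. So $|w|\le C'$.

Cover $M$ by finitely many charts carrying orthonormal frames $X_1,\dots,X_{4n}$ in which $I,J,K$ have constant matrices. Given a point $x_0$, let $A$ be the minimiser in \eqref{bell} at $x_0$. Extend it as a constant matrix and put
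\[
L=\sum A^{ij}\big(X_iX_j-\nabla_{X_i}X_j\big).
\]
Then $Lw=\tr(A\,\cH w)$. By \eqref{bell} the function
\[
E=Lw+1-\nu(A)ke^{\lambda w}-\beta(w-\psi)
\]
is nonnegative near $x_0$ and vanishes at $x_0$.

Given a unit vector $\xi$ at $x_0$, let $V$ be the vector field with affine coefficients in the chart such that $V(x_0)=\xi$ and $[X_i,V](x_0)=0$ for all $i$. Its derivatives are bounded by $C$. The second order part of $[L,V]$ vanishes at $x_0$, and so does the third order part of $[L,V^2]=[L,V]V+V[L,V]$. Thus at $x_0$
\begin{equation}\label{comm}
|[L,V]w|\le C|dw|,\qquad|[L,V^2]w|\le C(|dw|+|\nabla dw|).
\end{equation}

\emph{First derivatives.} Choose $(x_0,\xi)$ with $\xi w=\Lambda_1:=\max|dw|$. The function $Vw-\Lambda_1|V|$ has a local maximum at $x_0$, so $LVw\le C\Lambda_1$ there. From $VE(x_0)=0$ and $\lambda\ge0$ we get $VLw\ge\beta\Lambda_1-C'$. Hence \eqref{comm} gives $\beta\Lambda_1\le C\Lambda_1+C'$. For $\beta_0$ large this means that $\Lambda_1\le C'$.

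\emph{Second derivatives.} Choose $(x_0,\xi)$ maximising $\nabla dw(\xi,\xi)$, and call the maximum $\Lambda_2\ge0$. The equation gives $g+\cH w>\beta(w-\psi)g$. So the trace of $\nabla dw$ is bounded below, and $|\nabla dw|\le C\Lambda_2+C'$.

Put $Z=\nabla_VV$. The function $V^2w-Zw-\Lambda_2|V|^2$ has a local maximum at $x_0$, so at this point
\[
LV^2w\le LZw+C\Lambda_2 .
\]
From $ZE(x_0)=0$ we get $|ZLw|\le C'$, and $[L,Z]$ has order two. Together with \eqref{comm} this yields $V^2Lw\le C\Lambda_2+C'$. On the other hand $V^2E\ge0$ and $V^2w=\Lambda_2+Zw$ at $x_0$, whence
\[
V^2Lw\ge\beta V^2(w-\psi)+\nu(A)V^2(ke^{\lambda w})\ge\beta\Lambda_2-C' .
\]
For $\beta_0$ large we conclude that $\Lambda_2\le C'$.
\end{proof}

As a first application we identify $\cP$. For related approximation theorems see \cite{HLP}.

\begin{corollary}\label{visc}
A continuous function $u$ belongs to $\cP$ if and only if $g+\cH\phi\ge0$ at $x$ whenever a $C^2$ function $\phi$ touches $u$ locally from above at $x$.
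\end{corollary}

\begin{proof}
The condition is necessary because viscosity inequalities pass to uniform limits. Conversely, fix $\eta>0$ and a smooth $\psi'$ with $|\psi'-u|\le\eta$. For large $\beta$ choose a smooth $\psi$ with $|\psi-u|\le\eta/\beta$, and solve \eqref{res} with $\lambda=0$, $k=\eta$.

At a maximum of $u-w$ we have $\beta(w-\psi)\ge\cG(0,\eta)=-\eta$. Hence $w\ge u-2\eta/\beta$ on $M$. It follows that $g+\cH w>\beta(w-\psi)g\ge-3\eta g$, so $w/(1+3\eta)$ is $\Om$-psh. At a maximum of $w-\psi'$ we have $\beta(w-\psi)\le C(\psi')$. Therefore $|w-u|\le3\eta$ when $\beta$ is large enough.
\end{proof}

For linear elliptic inequalities with smooth coefficients the viscosity and distributional notions agree \cite{Is}. So $\cP$ is also the set of continuous $u$ with $\Om_u\ge0$ in the sense of currents.

\begin{proposition}\label{expo}
For smooth $f>0$ and $\lambda>0$ there is a limit solution $u$ with density $e^{\lambda u}f$.
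\end{proposition}

\begin{proof}
We use the classical iteration of a monotone concave operator \cite{Kra}. Fix $\beta=\beta_0$, and let $w=R\psi$ denote the solution of
\[
\cG\big(g+\cH w,(e^{\lambda w}f)^{1/n}\big)=\beta(w-\psi).
\]
By the maximum principle $R$ preserves order. A convex combination of solutions is a subsolution for the same combination of the data, so $R$ is concave.

Choose constants $a,b$ with $e^{\lambda(a+1)}f\le2^{-n}$ and $e^{\lambda b}f\ge1$. Put $\tau=1/(2\beta)$ and $\vartheta=\tau/(b-a)\in(0,1)$. Comparison with constants gives $Rb\le b$ and $Ra\ge a+\tau$. So the functions $w_j=R^jb$ decrease and lie between $a$ and $b$. We claim that
\[
w_i\ge(1-\theta_j)w_j+\theta_ja\quad\text{for }i\ge j,\qquad\text{where }\theta_j=(1-\vartheta)^j .
\]
This is clear for $j=0$. If it holds for $j$, then applying $R$ we get
\[
w_{i+1}-a\ge(1-\theta_j)(w_{j+1}-a)+\theta_j\tau\ge(1-\theta_{j+1})(w_{j+1}-a),
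\]
because $\tau\ge\vartheta(w_{j+1}-a)$. The claim follows, and it shows that $w_j$ converges uniformly to some $u$. Since $\beta(w_{j+1}-w_j)\to0$ uniformly, $u$ is a limit solution.
\end{proof}

\begin{theorem}\label{exist}
Let $0\le f\in L^p$ have positive integral. There is exactly one constant $c$ for which $\Om_u^n=cf\Om^n$ has a solution $u\in\cP$, and $c>0$. If $f$ is smooth and positive, one can take $u$ to be a limit solution.
\end{theorem}

\begin{proof}
Take smooth positive $f_j\to f$ in $L^p$, and apply Proposition~\ref{expo} with $\lambda=1/j$. Subtracting constants we obtain limit solutions $u_j$ with $\sup u_j=0$ and densities $c_je^{u_j/j}f_j$. For smooth $\Om$-psh $w$ we have $\cD(g+\cH w)\,\Om^n\le\Om_w\wedge\Om^{n-1}$. So Lemmas~\ref{limweak}, \ref{parts} and \ref{linear}(a) give
\[
c_j^{1/n}\int_M(e^{u_j/j}f_j)^{1/n}\,d\mu\le1+C\|u_j\|_1\le C .
\]
As $u_j/j\to0$ in $L^1$, the integral tends to $\int f^{1/n}d\mu>0$. Hence the $c_j$ are bounded, and the densities are bounded in $L^p$.

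By Proposition~\ref{unif}(a) the $u_j$ are uniformly bounded. Along a subsequence $c_j\to c$ and $u_j$ converges in $L^1$. By Proposition~\ref{unif}(b) it converges uniformly, and the limit satisfies $\Om_u^n=cf\Om^n$. If $f$ is smooth and positive we take $f_j=f$.

Proposition~\ref{minp} with $v=0$ excludes $c=0$. If $(u',c')$ were a solution with $c'>c$, that proposition would fail for $v=(1-\sigma)u'$ with $\sigma$ small. So $c$ is unique.
\end{proof}

Finally we show that \emph{every} weak solution has good smooth approximations. The use of an exponential term for this purpose is suggested in \cite[Remark 3.11]{KN}.

\begin{lemma}\label{approx}
Let $v\in\cP$ and $\Om_v^n=f\Om^n$ with $f\in L^p$. Then $v$ is a uniform limit of smooth $\Om$-psh functions whose densities converge to $f$ in $L^1$ and almost everywhere. If $f\ge c_0>0$, these densities can be taken to be at least $c_0/2$.
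\end{lemma}

\begin{proof}
Choose smooth $\psi_j\to v$ uniformly, and smooth positive $f_j\to f$ in $L^p$, with $f_j\ge c_0$ in the second case. Proposition~\ref{expo} provides limit solutions $v_j$ with densities $e^{v_j-\psi_j}f_j$. We show that $v_j\to v$ uniformly.

By Lemma~\ref{barrier} there are $w_j\in\cP$ with $-1\le w_j\le0$ and $\Om_{w_j}^n\ge b_j|f_j-f|\,\Om^n$, where $b_j\to\infty$. Fix $0<s<1/4$, and let $j$ be so large that $s^nb_j\ge2$.

For $z=(1-2s)v+sw_j$, inequality \eqref{super} gives $\Om_z^n\ge(1-2s)^nf_j\Om^n$. By Proposition~\ref{minp} we must have $e^{v_j-\psi_j}\ge(1-2s)^n$ at some minimum point of $v_j-z$. Hence $v_j\ge v-Cs-o(1)$ on $M$, with $C$ depending on $\|v\|_\infty$.

For $z'=(1-2s)v_j+sw_j$ we have
\[
\Om_{z'}^n\ge\big((1-2s)^ne^{v_j-\psi_j}f_j+2|f_j-f|\big)\Om^n .
\]
By the same proposition $(1-2s)^ne^{v_j-\psi_j}\le1$ at some minimum point of $v-z'$. Hence $v_j\le v+Cs+o(1)$. As $s$ is arbitrary, $v_j\to v$ uniformly.

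Lemma~\ref{limweak} now gives smooth $\Om$-psh functions converging uniformly to $v$, with densities $F_j\ge(1-o(1))f_j$. By weak convergence $\int F_j\,d\mu\to\int f\,d\mu$. So $F_j\to f$ in $L^1$, and almost everywhere along a subsequence.
\end{proof}

\section{Stability estimates and uniqueness}\label{S4}

In this section $u,v\in\cP$ satisfy
\[
\Om_u^n=f\Om^n,\qquad\Om_v^n=h\Om^n,\qquad\|f\|_p,\|h\|_p\le B,\qquad\sup u=\sup v=0 .
\]
By Proposition~\ref{unif} we have $|u|,|v|\le H=H(B)$. We write
\[
\varphi=u-v-\min_M(u-v).
\]
The two lemmas below correspond to Lemmas 3.4 and 3.5 of \cite{KN}.

\begin{lemma}\label{bottom}
There are $C_1,\delta>0$, depending on $B$, such that $\Vol\{\varphi<C_1\ve\}\ge\delta$ for every $\ve>\|(f^{1/n}-h^{1/n})_+\|_{np}$.
\end{lemma}

\begin{proof}
Put $s=2\ve/m$, $C_1=8(H+1)/m$ and $U=\{\varphi<C_1\ve\}$. If $s\ge1/2$ then $U=M$, so assume $s<1/2$. Let
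\[
k=\frac{(f^{1/n}-h^{1/n})_+}{2\ve}+\frac3m\,f^{1/n}\mathbf 1_U .
\]
Suppose that $\Vol(U)<\delta$. For $\delta=\delta(B)$ small, H\"older's inequality gives $\|k\|_{nq}\le1$. Let $w$ be the barrier of Lemma~\ref{barrier}, and set $z=(1-2s)v+sw$.

Apply \eqref{mink} to the smooth approximations of $v$ and $w$ from Lemmas~\ref{approx} and \ref{barrier}, and use Fatou's lemma. On $U$ this gives
\[
\Om_z^n\ge\Big((1-2s)h^{1/n}+(f^{1/n}-h^{1/n})_++3sf^{1/n}\Big)^n\Om^n\ge(1+s)^n\,\Om_u^n .
\]
Since $u-z=u-v+s(2v-w)$, at each minimum point of $u-z$ we have $\varphi\le s(2H+1)<C_1\ve$. So all such points lie in $U$, contrary to Proposition~\ref{minp}.
\end{proof}

\begin{lemma}[dyadic collars]\label{collars}
Assume that $f\ge c_0>0$. For every $t>\|(f-h)_+\|_1$ and every integer $N\ge1$,
\[
\Vol\{\varphi<t\}\cdot\Vol\{\varphi>2^Nt\}\le C(B,c_0)\,N^{-1/2}.
\]
\end{lemma}

\begin{proof}
The constants below depend only on $c_0$ and on the uniform bound for $u,v$. So by Lemma~\ref{approx} and Fatou's lemma we may assume that $u,v$ are smooth. Put
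\[
T=\sum_{i=0}^{n-1}\Om_u^i\wedge\Om_v^{n-1-i},\qquad\text{so that}\quad\ddJ\varphi\wedge T=(f-h)\Om^n .
\]
Fix $a\ge t$ and consider the collar $W_a=\{a<\varphi<2a\}$. The convex function $\chi(s)=(3a-s)_+^3/(6a^2)$ satisfies $0\le\chi\le5a$ and $0\le-\chi'\le5$ on $[0,\infty)$, and $\chi''\ge1/a$ on $[0,2a]$. By Lemma~\ref{parts} and \eqref{CLN},
\begin{equation}\label{energy}
\begin{aligned}
\frac1a\int_{W_a}\partial\varphi\wedge\partial_J\varphi\wedge T
&\le\int_M\ddJ\chi(\varphi)\wedge T-\int_M\chi'(\varphi)(f-h)\,d\mu\\
&\le Ca+5t\le Ca .
\end{aligned}
\end{equation}

Diagonalise $\Om_u$ at a point, with eigenvalues $\lambda_i$. Let $p_i\ge0$ be the diagonal entries of $\partial\varphi\wedge\partial_J\varphi$, so that $4\sum p_i=|d\varphi|^2$. Then
\[
\frac{\Om_u\wedge\Om^{n-1}}{\Om^n}\cdot\frac{\partial\varphi\wedge\partial_J\varphi\wedge\Om_u^{n-1}}{\Om^n}
=\frac f{n^2}\sum_i\lambda_i\sum_i\frac{p_i}{\lambda_i}\ge\frac{c_0}{4n^2}|d\varphi|^2 .
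\]
The Cauchy-Schwarz inequality and \eqref{energy} give
\[
\Big(\int_{W_a}|d\varphi|\,d\mu\Big)^2\le Ca^2\int_{W_a}\Om_u\wedge\Om^{n-1}.
\]
The $L^1$ Poincar\'e inequality for $\zeta=\min\{\max\{\varphi,a\},2a\}$ gives
\[
a\Vol\{\varphi\le a\}\Vol\{\varphi\ge2a\}\le\iint|\zeta(x)-\zeta(y)|\,d\mu\,d\mu\le C\int_{W_a}|d\varphi|\,d\mu .
\]
Therefore, for each of the values $a=t,2t,\dots,2^{N-1}t$,
\[
\big(\Vol\{\varphi<t\}\Vol\{\varphi>2^Nt\}\big)^2\le C\int_{W_a}\Om_u\wedge\Om^{n-1}.
\]
These $N$ collars are disjoint. Summing and using \eqref{CLN} we get the lemma.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\ve>\|f^{1/n}-h^{1/n}\|_{np}$. By H\"older's inequality $\|f-h\|_1<t:=C_2\ve$, with $C_2=C_2(B)\ge C_1$. Lemma~\ref{bottom}, applied to the pairs $(u,v)$ and $(v,u)$, gives
\[
\Vol\{\varphi<t\}\ge\delta,\qquad\Vol\{\varphi>\max\varphi-t\}\ge\delta .
\]
Choose $N$ with $C(B,c_0)N^{-1/2}<\delta^2$. Then Lemma~\ref{collars} forces $\max\varphi-t<2^Nt$. By the normalisation $u-v$ vanishes somewhere, so
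\[
\|u-v\|_\infty\le\max\varphi\le(2^N+1)C_2\,\ve .\qedhere
\]
\end{proof}

The uniqueness in Theorem A follows. The same lemmas give a one-sided statement, which we need in Section~\ref{S6}.

\begin{corollary}[strong minimum principle]\label{strong}
If $0<c_0\le f\le h$, then $u-v$ is constant. In particular $f=h$ almost everywhere.
\end{corollary}

\begin{proof}
Now both lemmas apply for all $\ve,t>0$. They give $\Vol\{\varphi>2^Nt\}\le C\delta^{-1}N^{-1/2}$. Let $t\to0$ and then $N\to\infty$. The open set $\{\varphi>0\}$ has measure zero, so it is empty.
\end{proof}

\section{H\"older continuity}\label{S5}

As in the complex case \cite{DDGHKZ,KN}, we apply Proposition~\ref{unif}(b) to a regularisation of $u$. We use a sup-convolution, as Cheng and Xu \cite{CX} did for complex Hessian equations. The logarithmic penalty is modelled on the Kiselman-Legendre transform. It makes the loss of positivity independent of the scale.

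\begin{lemma}\label{supconv}
There are $r_0\in(0,1)$ and $C_0>0$, depending only on the manifold, with the following property. Let $u\in\cP$, $s,\delta>0$, $0<r\le r_0$, and
\[
v(x)=\max_{d(x,y)\le r}\Big\{u(y)-s\log\big(1+d(x,y)^2/\delta^2\big)\Big\}.
\]
If for each $x$ the maximum is attained at some $y$ with $d(x,y)<r$, then $v/(1+C_0s)\in\cP$.
\end{lemma}

\begin{proof}
The function $v$ is continuous, and we check the condition of Corollary~\ref{visc}. Fix a connection preserving $g,I,J,K$. For nearby points $x,y$ let $P_{xy}$ be its parallel transport along the shortest geodesic, and put
\[
\Phi_{xy}=\exp^\nabla_y\circ P_{xy}\circ(\exp_x^\nabla)^{-1},\qquad\rho_{xy}(z)=d\big(z,\Phi_{xy}(z)\big)^2 .
\]
The function $\rho_{xy}(z)$ is smooth in $(x,y,z)$ and vanishes to second order along $\{x=y\}$. So do its derivatives in $z$. Since $\rho_{xy}(x)=d(x,y)^2$, we get $|\nabla d\rho_{xy}|\le C_0\rho_{xy}$ at $z=x$. By concavity of the logarithm, $\zeta=s\log(1+\rho_{xy}/\delta^2)$ satisfies $\cH\zeta\le C_0s\,g$ at $x$.

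Let $\phi$ touch $v$ from above at $x$, and let $y$ be a maximiser with $d(x,y)<r$. Then $(\phi+\zeta)\circ\Phi_{xy}^{-1}$ touches $u$ from above at $y$. In $\nabla$-normal coordinates centred at $x$ and $y$, the Christoffel symbols vanish at the centres and $\Phi_{xy}$ is the linear map $P_{xy}$, which preserves $g,I,J,K$. Hence $g+\cH(\phi+\zeta)\ge0$ at $x$, and so $(1+C_0s)g+\cH\phi\ge0$ there.
\end{proof}

\begin{proof}[End of proof of Theorem A]
Let $u\in\cP$ be a solution, with $|u|\le H$. Put
\[
\ve=\frac1{2(1+2C_0H)},\qquad\Lambda=e^{1/\ve},\qquad\alpha=\min\{\kappa,\ve\log2\},
\]
so that $\Lambda^\alpha\le2$. For $\tau>0$ let $\ell\ge0$ be the least constant such that
\[
u(y)-u(x)\le\ell\,d(x,y)^\alpha+\tau\qquad\text{for all }x,y .
\]
It is enough to bound $\ell$ independently of $\tau$. Suppose $\ell>0$. Then equality holds for some $x_0\ne y_0$. Write
\[
\delta=d(x_0,y_0),\qquad b=u(y_0)-u(x_0)=\ell\delta^\alpha+\tau\le2H .
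\]
If $\Lambda\delta>r_0$, then $\ell\le2H(\Lambda/r_0)^\alpha$.

Otherwise define $v$ as in Lemma~\ref{supconv}, with $s=\ve b$ and $r=\Lambda\delta$. When $d(x,y)=r$ we have
\[
u(y)-u(x)\le\Lambda^\alpha b\le2b<s\log(1+\Lambda^2),
\]
so such $y$ is not a maximiser and the lemma applies. As $u\le v\le H$, the function
\[
v'=\frac v{1+C_0s}-C_0sH\in\cP
\]
satisfies $v-2C_0sH\le v'\le v$ and $|v'|\le2H$. Since $v(x_0)\ge u(y_0)-s$, we get
\[
(v'-u)(x_0)\ge b-(1+2C_0H)s=b/2 .
\]
By Lemma~\ref{linear}(b), $\|(v'-u)_+\|_1\le C\Lambda\delta$. So Proposition~\ref{unif}(b) gives $b\le C\delta^\kappa$. Hence $\ell\le b\,\delta^{-\alpha}\le C$.
\end{proof}

\section{Smoothness outside a set of measure zero}\label{S6}

Let $f$ be smooth and positive. We absorb the constant $c$ in $f$ and write $k=f^{1/n}$. By Theorem~\ref{exist} and uniqueness, $u$ is a limit solution. Let $G$ be the set of points at which some $C^2$ function touches $u$ locally from below. It is a countable union of closed sets.

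The next proof is global. If $M\setminus G$ had positive measure, then removing mass from it would produce a strict subsolution on $G$. We show that this is incompatible with the Alexandrov-Bakelman-Pucci argument, which was brought to compact manifolds by B\l ocki \cite{Bl}.

\begin{proposition}\label{below}
The set $M\setminus G$ has measure zero.
\end{proposition}

\begin{proof}
Suppose not. Let $h=f$ on $G$ and $h=f/2$ on $M\setminus G$. By Theorem~\ref{exist} there are $v\in\cP$ and $c>0$ with $\Om_v^n=ch\Om^n$. If $c\le1$, then $ch\le f$, with strict inequality on a set of positive measure. This contradicts Corollary~\ref{strong}. So $c>1$, and we can fix $\sigma>0$ with $(1-2\sigma)c^{1/n}>1$.

Let $v_j$ be the smooth approximations of $v$ from Lemma~\ref{approx}, and put
\[
E_j=\big\{x\in G:\ (1-2\sigma)\,\cD(g+\cH v_j)\le k\big\}.
\]
Almost everywhere on $G$ we have $\cD(g+\cH v_j)\to c^{1/n}k$, so $\Vol(E_j)\to0$. We shall reach a contradiction by bounding $\Vol(E_j)$ from below independently of $j$.

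Fix $j$ and put $z=(1-2\sigma)v_j$. Translate a chart from a fixed finite atlas so that its origin is a minimum point of $u-z$. It contains a ball $\{|x|\le\rho\}$, with $\rho$ depending only on the atlas. Let $u_i,s_i$ be as in \eqref{limit}, and let $\eta>0$ be small in terms of $\sigma$ and the manifold.

For large $i$ and every $|y|\le\rho/4$, the minimum of
\[
u_i(x)-z(x)+\eta|x-y|^2\qquad\text{over }|x|\le\rho
\]
is attained only at interior points. Let $\Gamma_i$ be the compact set of all these points, as $y$ varies. At $x\in\Gamma_i$ the Euclidean derivatives satisfy
\[
y=x+\frac{D(u_i-z)}{2\eta},\qquad|D(u_i-z)|\le C\eta,\qquad N:=D^2(u_i-z)+2\eta\,\mathrm{Id}\ge0 .
\]
By the choice of $\eta$ it follows that $\cH(u_i-z)\ge\pi N-\sigma g$. For large $i$ also $|s_i|\le\sigma$, and then
\[
g+\cH u_i-s_ig\ge(1-2\sigma)(g+\cH v_j)+\pi N .
\]
Applying $\cD$ and \eqref{mink} we get
\begin{equation}\label{contact}
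k\ge(1-2\sigma)\,\cD(g+\cH v_j)+({\det}_gN)^{1/4n}\qquad\text{on }\Gamma_i .
\end{equation}
The map $x\mapsto x+D(u_i-z)/(2\eta)$ sends $\Gamma_i$ onto the ball of radius $\rho/4$. By \eqref{contact} its Jacobian $\det(N/2\eta)$ is at most $C(\max k/\eta)^{4n}$ on $\Gamma_i$. Hence $\Vol(\Gamma_i)\ge\delta_0$, with $\delta_0>0$ independent of $i$ and $j$.

The set $\Gamma$ of points lying in infinitely many $\Gamma_i$ also has volume at least $\delta_0$. If $x\in\Gamma$, then a subsequence of the corresponding points $y_i$ converges to some $y$, and $u-z+\eta|\cdot-y|^2$ has a local minimum at $x$. Since $z$ is smooth, $x\in G$. By \eqref{contact}, $x\in E_j$. Thus $\Vol(E_j)\ge\delta_0$, a contradiction.
\end{proof}

We combine this with two results from elliptic theory.
\begin{itemize}
\item[(T)] (Trudinger \cite{Tr}.) A continuous viscosity subsolution of a linear, uniformly elliptic equation with smooth coefficients is touched from above by a $C^2$ function at almost every point.
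\item[(S)] (Savin \cite[Theorem 1.1]{Sa}.) Let $F(N,\xi,y)$, $y\in B_1$, be nondecreasing in the symmetric matrix $N$, with $F(0,0,y)=0$. Suppose that for $|N|,|\xi|\le1$ it is uniformly elliptic and bounded in $C^2$. Then every viscosity solution of $F(D^2w,Dw,y)=0$ in $B_1$ with $\|w\|_\infty\le\ve_0$ is of class $C^{2,\alpha}$ in $B_{1/2}$. Here $\ve_0>0$ depends only on the dimension and the above bounds.
\end{itemize}
The use of (S) to prove partial regularity follows \cite{ASS}.

\begin{proof}[Proof of Theorem C]
First we show that $u$ has a second order Taylor expansion almost everywhere. On a coordinate ball let $u_l^-$ be the supremum of the paraboloids with Hessian $-l\,\mathrm{Id}$ lying below $u$. Let $u_l^+$ be the infimum of those with Hessian $l\,\mathrm{Id}$ lying above $u$. We have $\Delta u\ge-4n$ in the viscosity sense. So by (T) and Proposition~\ref{below} the sets $\{u_l^-=u_l^+\}$, $l\in\mathbb N$, cover almost all of the ball. By Alexandrov's theorem $u_l^\pm$ have second order expansions almost everywhere. At a density point of $\{u_l^-=u_l^+\}$ where both expansions exist they coincide, and then $u$ has the same expansion.

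Take such a point as the origin, and let $P$ be the Taylor polynomial of $u$. In coordinates the equation $\cG(g+\cH u,k)=0$ reads $F(D^2u,Du,x)=0$. Here $F$ is smooth for all values of its arguments, and its derivative in the first one is positive definite. Testing the viscosity inequalities with $P\pm\ve|x|^2$ gives $F(D^2P,DP(0),0)=0$.

As $r\to0$, the functions $u_r(y)=r^{-2}(u-P)(ry)$ tend to zero uniformly on $B_1$. They solve $F_r(D^2u_r,Du_r,y)=0$ in the viscosity sense, where
\[
F_r(N,\xi,y)=F\big(D^2P+N,\;DP(ry)+r\xi,\;ry\big).
\]
For $r=0$ the zero function is a solution, and the linearisation at it is an elliptic operator with constant coefficients and no lower order terms. So for small $r$ the implicit function theorem gives solutions $\zeta_r$ of the equation $F_r=0$, vanishing on $\partial B_1$, with $\zeta_r\to0$ in $C^{4,1/2}(\overline B_1)$. The operators
\[
(N,\xi,y)\longmapsto F_r\big(D^2\zeta_r(y)+N,\;D\zeta_r(y)+\xi,\;y\big)
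\]
satisfy the assumptions of (S) uniformly in $r$. Applying (S) to $u_r-\zeta_r$ we see that $u$ is $C^{2,\alpha}$ near the origin. By the Schauder estimates it is smooth there, and the equation $\cG=0$ gives $\Om_u>0$. Thus the open set of points near which $u$ is smooth and $\Om_u>0$ has full measure.

Finally, let $\Om$ be HKT and let the canonical bundle be holomorphically trivial. By \cite{V07} the holonomy of $\nabla$ lies in $SL(n,\mathbb H)$. So there is a parallel, and hence holomorphic, form $\Theta=f\Om^n$ with $f>0$. Let $u$ be the solution for this $f$. On $M\setminus\Sigma$ the form $\Om_u$ is positive and $\partial$-closed, and $\Om_u^n=c\,\Theta$. Its Riemannian volume form is a constant multiple of $\Theta\wedge\overline\Theta$, so it is Chern-Ricci flat. An HKT metric whose form has parallel top power is balanced \cite{V09}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A03} S. Alesker, \emph{Quaternionic Monge-Amp\`ere equations}, J. Geom. Anal. 13 (2003).

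\bibitem{A13} S. Alesker, \emph{Solvability of the quaternionic Monge-Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric}, Adv. Math. 241 (2013).

\bibitem{AS13} S. Alesker and E. Shelukhin, \emph{On a uniform estimate for the quaternionic Calabi problem}, Israel J. Math. 197 (2013).

\bibitem{AS17} S. Alesker and E. Shelukhin, \emph{A uniform estimate for general quaternionic Calabi problem}, Adv. Math. 316 (2017).

\bibitem{AV06} S. Alesker and M. Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. 16 (2006).

\bibitem{AV10} S. Alesker and M. Verbitsky, \emph{Quaternionic Monge-Amp\`ere equation and Calabi problem for HKT-manifolds}, Israel J. Math. 176 (2010).

\bibitem{ASS} S. Armstrong, L. Silvestre and C. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. 65 (2012).

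\bibitem{Bl} Z. B\l ocki, \emph{On uniform estimate in Calabi-Yau theorem}, Sci. China Ser. A 48 (2005).

\bibitem{CX} J. Cheng and Y. Xu, \emph{Regularization of $m$-subharmonic functions and H\"older continuity}, arXiv:2208.14539.

\bibitem{DDGHKZ} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej and A. Zeriahi, \emph{H\"older continuous solutions to Monge-Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014).

\bibitem{DK} S. Dinew and S. Ko\l odziej, \emph{Pluripotential estimates on compact Hermitian manifolds}, Adv. Lect. Math. 21 (2012).

\bibitem{DS} S. Dinew and M. Sroka, \emph{On the Alesker-Verbitsky conjecture on hyperK\"ahler manifolds}, Geom. Funct. Anal. 33 (2023).

\bibitem{GTV} G. Gentili, A. Trusiani and L. Vezzoni, \emph{Continuous solutions to the quaternionic Monge-Amp\`ere equation on locally flat HKT manifolds}, arXiv:2609.21528.

\bibitem{GV} G. Gentili and L. Vezzoni, \emph{HKT geometry on locally conformally hyperk\"ahler manifolds}, arXiv:2610.07897.

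\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GL} V. Guedj and C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 3: solving Monge-Amp\`ere equations on hermitian manifolds}, J. Reine Angew. Math. 800 (2023).

\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem on Riemannian manifolds}, J. Differential Geom. 88 (2011).

\bibitem{HLP} F. R. Harvey, H. B. Lawson and S. Pli\'s, \emph{Smooth approximation of plurisubharmonic functions on almost complex manifolds}, Math. Ann. 366 (2016).

\bibitem{Is} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. 38 (1995).

\bibitem{KN15} S. Ko\l odziej and N. C. Nguyen, \emph{Weak solutions to the complex Monge-Amp\`ere equation on Hermitian manifolds}, Contemp. Math. 644 (2015).

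\bibitem{KN} S. Ko\l odziej and N. C. Nguyen, \emph{Stability and regularity of solutions of the Monge-Amp\`ere equation on Hermitian manifolds}, Adv. Math. 346 (2019); arXiv:1501.05749.

\bibitem{Kra} M. A. Krasnosel'skii, \emph{Positive solutions of operator equations}, Noordhoff, 1964.

\bibitem{Kr} N. V. Krylov, \emph{Controlled diffusion processes}, Springer, 1980.

\bibitem{LPT} C. H. Lu, T.-T. Phung and T.-D. T\^o, \emph{Stability and H\"older regularity of solutions to complex Monge-Amp\`ere equations on compact Hermitian manifolds}, Ann. Inst. Fourier 71 (2021).

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem{Sr20} M. Sroka, \emph{Weak solutions to the quaternionic Monge-Amp\`ere equation}, Anal. PDE 13 (2020).

\bibitem{Sr24} M. Sroka, \emph{Sharp uniform bound for the quaternionic Monge-Amp\`ere equation on hyperhermitian manifolds}, Calc. Var. Partial Differential Equations 63 (2024).

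\bibitem{TW} V. Tosatti and B. Weinkove, \emph{The complex Monge-Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010).

\bibitem{Tr} N. Trudinger, \emph{On the twice differentiability of viscosity solutions of nonlinear elliptic equations}, Bull. Austral. Math. Soc. 39 (1989).

\bibitem{V07} M. Verbitsky, \emph{Hypercomplex manifolds with trivial canonical bundle and their holonomy}, Amer. Math. Soc. Transl. Ser. 2, 221 (2007).

\bibitem{V09} M. Verbitsky, \emph{Balanced HKT metrics and strong HKT metrics on hypercomplex manifolds}, Math. Res. Lett. 16 (2009).

\bibitem{Y} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
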